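\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corol}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\finishproof}{\hfill $\Box$ \vspace{3mm}}
\newcommand{\T}{{\bf T}}\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}\newcommand{\C}{{\bf C}}
\newcommand{\im}{{\rm Im}\,}\newcommand{\dist}{{\rm dist}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title{KAM Theorem for Gevrey Hamiltonians\\ under the Optimal Arithmetic Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We construct Whitney smooth families of KAM tori for Hamiltonians of Gevrey index $\rho>1$ under the condition $\ln|\la k,\omega\ra|^{-1}\le o(|k|^{1/\rho})$, which is also necessary. More precisely, let $\beta$ be the upper limit of $|k|^{-1/\rho}\ln|\la k,\omega\ra|^{-1}$. The critical Gevrey width for the stability of the torus lies between $2\beta$ and $2(n-1)\beta$, so it equals $2\beta$ for $n=2$ degrees of freedom. In every dimension $2$ and $2(n-1)$ are the best constants independent of $\rho$. The same bounds hold in other ultradifferentiable classes, including quasi-analytic ones.
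\end{abstract}

\section{\it KAM theorem for Gevrey Hamiltonians}

Throughout, $n\ge2$, $\T^n=\R^n/2\pi\Z^n$, $\rho>1$ and $a=1/\rho$. We ask which invariant tori of an integrable Hamiltonian survive all small perturbations of Gevrey index $\rho$, and how much regularity they lose. For integer vectors we put $|k|=\sum|k_i|$. Other vectors carry the maximum norm, and matrices the associated operator norm. The actions range over a bounded domain $D\subset\R^n$. For a function $f$ on $\T^n\times D$ with Fourier coefficients $\hat f(k,I)$ we set
\[
\|f\|_{s,L}=\sup_{k,\alpha,I}\ e^{s|k|^a}L^{-|\alpha|}\alpha!^{-\rho}\,|\partial_I^\alpha\hat f(k,I)| ,
\]
and we write $\|f\|_s$ if $f$ depends on the angles only. We call $s>0$ the {\em width}. A function belongs to the Gevrey class ${\cal G}^\rho$ exactly when one of these norms is finite.

The integrable Hamiltonian $H^0(I)$ is assumed non-degenerate: $\nabla H^0:D\to\Omega$ is a diffeomorphism, with inverse $g$, and for some $R\ge1$
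\[
|\partial^\alpha H^0|,\ |\partial^\alpha g|\ \le\ R^{|\alpha|+1}\alpha!^{\rho}\qquad\mbox{for all }\alpha .
\]
A {\em KAM torus} of a real Hamiltonian $H$ with frequency $\omega$ is a $C^1$ embedding $\Phi:\T^n\to\T^n\times D$ such that $X_H\circ\Phi={\cal L}_\omega\Phi$, where ${\cal L}_\omega=\la\omega,\partial_\theta\ra$.

The small divisors are measured by a non-decreasing function $\psi:[1,\infty)\to[0,\infty)$. Let $\Omega_\kappa$ consist of the $\omega\in\Omega$ with $\dist(\omega,\partial\Omega)\ge\kappa$ and
\[
|\la k,\omega\ra|\ \ge\ \kappa\,e^{-\psi(|k|)},\qquad 0\ne k\in\Z^n .
\]
We put
\[
\psi^*(t)=t\int_t^\infty\frac{\psi(x)}{x^2}\,dx,\qquad b(\psi)=\limsup_{t\to\infty}\,t^{-a}\psi^*(t).
\]
Clearly $\psi\le\psi^*$ and $b(\psi)\le\frac{\rho}{\rho-1}\limsup t^{-a}\psi(t)$. Thus $b(\psi)=0$ if and only if $\psi(t)=o(t^a)$.

\begin{Theorem}\label{main}
Let $\ell\ge0$ be an integer, $s'>0$ and $s>s'+(\ell+2)\,b(\psi)$. There are $\epsilon,C>0$, depending only on $n,\rho,R,\psi,s,s',\ell$, with the following property. If $0<\kappa\le1$ and
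\[
\epsilon_H:=\kappa^{-2}\|H-H^0\|_{s,1/\kappa}\le\epsilon ,
\]
then there is a map $\Phi=(\theta+u,\,g(\omega)+\kappa v):\T^n\times\Omega\to\T^n\times D$ such that
\begin{enumerate}
\item[{\rm(i)}] for each $\omega\in\Omega_\kappa$, $\Phi(\cdot,\omega)$ is a Lagrangian KAM torus of $H$ with frequency $\omega$;
\item[{\rm(ii)}] $\Phi$ is $C^\ell$ in $\omega$, and $\|\partial_\omega^\alpha(u,v)(\cdot,\omega)\|_{s'}\le C\kappa^{-|\alpha|}\epsilon_H$ for $|\alpha|\le\ell$ and $\omega\in\Omega$;
\item[{\rm(iii)}] if $\psi(t)=o(t^a)$, then {\rm(ii)} holds for all $\alpha$, with constants $C_\alpha$. If $\psi(t)=\tau\ln t$, one can take $C_\alpha=C^{|\alpha|+1}\alpha!^{\rho'}$, where $\rho'=\rho(\tau+1)+1$.
\end{enumerate}
\end{Theorem}

The Diophantine case $\psi=\tau\ln t$, with the exponent $\rho'$, is due to Popov \cite[Theorem 1.1]{Pop}. In that case we gain on three points: the bound is linear in $\epsilon_H$ rather than of order $\sqrt{\epsilon_H}$, the Gevrey constant in the actions may be as large as $\kappa^{-1}$, and the loss of width is arbitrarily small. Unlike \cite{Pop}, we do not track the dependence of $\epsilon$ on $s$. Proposition \ref{index} shows that $\rho'$ cannot be lowered.

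We turn to the sharpness of the arithmetic condition. For non-resonant $\omega\in\Omega$ let
\[
\psi_\omega(t)=\max_{0<|k|\le t}\ln^+|\la k,\omega\ra|^{-1},\qquad \beta(\omega)=\limsup_{t\to\infty}\,t^{-a}\psi_\omega(t).
\]
Call $\omega$ {\em $s$-stable} if, for all $L,\eta>0$, every $H$ with $\|H-H^0\|_{s,L}$ small enough has a KAM torus of frequency $\omega$ which is $\eta$-close in $C^1$ to $\theta\mapsto(\theta,g(\omega))$. The {\em critical width} $s_c(\omega)\in[0,\infty]$ is the infimum of such $s$.

\begin{Theorem}\label{crit}
For every $H^0$ as above and every non-resonant $\omega\in\Omega$,
\[
2\beta(\omega)\ \le\ s_c(\omega)\ \le\ 2b(\psi_\omega)\ \le\ 2\min\Big(n-1,\frac{\rho}{\rho-1}\Big)\beta(\omega).
\]
In particular $s_c(\omega)=2\beta(\omega)$ if $n=2$.
\end{Theorem}

\begin{corol}\label{iff}
The frequency $\omega$ is $s$-stable for all $s>0$ if and only if $\beta(\omega)=0$. It is $s$-stable for some $s$ if and only if $\beta(\omega)<\infty$.
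\end{corol}

To our knowledge, the weakest condition previously known to suffice for Gevrey Hamiltonians is $\int_1^\infty\psi_\omega(t)t^{-1-a}dt<\infty$, due to Bounemoura and F\'ejoz \cite{BF1}; see also \cite{BF2,LG}. Adapting an example of Bessi \cite{Be}, they showed that a torus with $\beta(\omega)>0$ can be destroyed by an arbitrarily small Gevrey perturbation, and they left the optimal condition open. Corollary \ref{iff} closes this gap. The closest earlier result is that of Bounemoura \cite{Bo}, who proved the analogue of Corollary \ref{iff} for the linearization of vector fields on $\T^n$. His sufficient width is $c(\rho)\beta$ with $c(\rho)\to\infty$ as $\rho\to1$, whereas ours stays bounded. For twist maps, Li, Liu and Wang \cite{LLW} treat frequencies with $\beta<\infty$ for a special family of analytic perturbations.

The linearized problem suggests that $s_c=2\beta$ in all dimensions. This is false.

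\begin{Theorem}\label{example}
Let $n\ge3$, $D=\{|I|<2\}$ and $H^0=\frac12\la I,I\ra$. For every $\rho>1$ there is $\omega$ with $\beta(\omega)=1$ and $s_c(\omega)>2$. The supremum of $s_c(\omega)$ over all $\rho>1$ and all $\omega$ with $\beta(\omega)=1$ equals $2(n-1)$.
\end{Theorem}

The method is not tied to the Gevrey scale. By a {\em gauge} we mean a continuous, strictly increasing function $A:[1,\infty)\to(0,\infty)$ such that $A(t)/\ln t\to\infty$ and $A^*$ is finite. Consider a weight $w=A_w^*$, where $A_w=w-tw'$ is a gauge, and assume that
\begin{equation}\label{W}
\frac{w(T)}{T}=o\Big(\frac{w(t)}t\Big)\quad\mbox{as }t\to\infty,\qquad T=e^{\eta w(t)},\quad\mbox{for every }\eta>0 .
\end{equation}
For large $t$ one may take $w=t^a$, $w=(\ln t)^p$ with $p>1$, $w=t(\ln t)^{-p}$ with $p>0$, or $w=t/\ln\ln t$. Let ${\cal B}_s$ be the space of real functions on $\T^n\times\R^n$ of the form
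\[
f=\int e^{i\la k,\theta\ra+i\la\xi,I\ra}d\mu(k,\xi),\qquad\mbox{with norm }\int e^{sw(1+|k|+|\xi|)}d|\mu|<\infty .
\]
Define $s_c^w(\omega)$ as before, using this norm, and let $\beta_w(\omega)=\limsup\psi_\omega/w$.

\begin{Theorem}\label{ultra}
Suppose that the entries of $\nabla^2H^0$ belong to every ${\cal B}_s$, that $\nabla^2H^0(I_0)$ is invertible, and that $\omega=\nabla H^0(I_0)$ is non-resonant. Then the torus $I=I_0$ satisfies
\[
2\beta_w(\omega)\le s_c^w(\omega)\le2(n-1)\beta_w(\omega).
\]
\end{Theorem}

It is conjectured in \cite{Bo} that in any reasonable non quasi-analytic class the condition which is optimal for the cohomological equation is optimal for nonlinear problems too. Theorem \ref{ultra} confirms this for invariant tori and the weights above, some of which are even quasi-analytic.

Some questions remain open. We do not have a formula for $s_c(\omega)$ when $n\ge3$, and we do not treat $s=s_c$. Our lower bounds exclude KAM tori that are $C^1$-close to the unperturbed one, not all invariant tori.

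The proof combines Moser's approximation by analytic functions \cite{Mo}, used in the Gevrey setting in \cite{Pop,Bo}, with Arnold's iteration step \cite{Ar}. The frequency is a parameter, as in \cite{Po1,Pop}. The iteration converges slowly, following R\"ussmann \cite{Ru} and P\"oschel \cite{Po2}, in whose work a tail integral like $\psi^*(t)/t$ measures the loss of analyticity; see also \cite{Ch}. To get sharp constants we read the size of the error and the width of the strip off a tangent line to a concave function, and we add each Fourier mode of $H$ only when the iteration reaches its order. In Sect.~2 we state a theorem with parameters, which is proved in Sect.~3. Sect.~4 contains the persistence results and Sect.~5 the lower bounds. The factor $n-1$ comes from a lemma on small divisors given in the Appendix.

\section{\it KAM theorem with parameters}

If $A$ is a gauge, integration by parts gives
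\begin{equation}\label{tangent}
{A^*}'(t)=\int_t^\infty\frac{dA(x)}x,\qquad A^*(t)=A(t)+t{A^*}'(t).
\end{equation}
So $A^*$ is increasing and concave, and its tangent at $t$ is $x\mapsto A(t)+x{A^*}'(t)$.

Fix a gauge $A$ and constants $0<\gamma<1$ and $\Lambda\ge1$, and put $W=(1+\gamma)A^*$. Write $z=(I,\omega)$. For a function $F$ on $\T^n\times\R^{2n}$, let $\|F\|_W$ be the infimum of the $\varepsilon$ for which $F=\sum_{m\ge1}F^{(m)}$, where the {\em blocks} $F^{(m)}$ are entire, periodic in $\theta$, real for real arguments, and
\begin{equation}\label{blocks}
|F^{(m)}(\theta,z)|\le\varepsilon\exp\big(-W(m)+m(|\im\theta|+\Lambda|\im z|)\big).
\end{equation}
We consider the family
\begin{equation}\label{family}
H(\theta,I;\omega)=\la\omega,I\ra+\la B(I,\omega)I,I\ra+F(\theta,I,\omega),
\end{equation}
where $B$ is a symmetric matrix. Let $\Omega_*\subset\R^n$ be any non-empty set of frequencies satisfying $|\la k,\omega\ra|\ge e^{-\psi(|k|)}$ for all $k\neq0$.

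\begin{Theorem}\label{param}
Suppose that $2\psi(t)\le(1-\gamma)A(t)$ for large $t$, that $\|B\|_W\le R$, and that $|B(0,\omega)^{-1}|\le R$ on $\Omega_*$. There are constants $\epsilon,C>0$ and $0<c\le\frac12$, and a sequence $t_j\ge1$ with $A(t_{j+1})\ge A(t_j)+1$, all independent of $B$, $F$ and $\Omega_*$, with the following property. If $\|F\|_W\le\epsilon$, there are real holomorphic maps $S_j(\theta,\omega)$, defined for
\[
|\im\theta|<{A^*}'(t_j),\qquad \dist(\omega,\Omega_*)<d_j:=c\,t_j^{-1}e^{-\psi(t_j)},
\]
such that
\begin{equation}\label{Sj}
|S_j|\le C\|F\|_W\exp\big(2\psi(t_j)-(1-\gamma/2)A(t_j)\big).
\end{equation}
For each $\omega\in\Omega_*$ the series $\sum S_j(\cdot,\omega)$ converges in $C^1(\T^n)$, its sum has norm at most $C\|F\|_W$, and $(\theta,0)+\sum S_j$ is a Lagrangian KAM torus of $H(\cdot\,;\omega)$ with frequency $\omega$.
\end{Theorem}

\section{\it Proof of Theorem \ref{param}}

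\subsection{\it The KAM step}

Let ${\cal V}_{\sigma,r}$ be the complex domain $|\im\theta|<\sigma$, $|I|<r$, $\dist(\omega,\Omega_*)<r$. A {\em normal form} is a real holomorphic function $N=e(\omega)+\la\omega,I\ra+Z(I,\omega)$ with $Z=O(|I|^2)$. In this subsection the constants depend only on $n$ and $R_1$.

\begin{prop}\label{step}
Let $R_1,K\ge1$, $0<r\le1$, $0<\eta\le1/16$ and $0<\sigma_+\le\sigma-4\eta$. Let $N$ be a normal form and $P$ a real holomorphic function on ${\cal V}_{\sigma,r}$, such that on this domain
\begin{itemize}
\item[{\rm(a)}] $|\partial_I^2Z|\le R_1$ and $|\partial_I^2Z(0,\omega)^{-1}|\le R_1$;
\item[{\rm(b)}] $|\la k,\partial_IN\ra|\ge r$ for $0<|k|\le K$;
\item[{\rm(c)}] $|P|\le\varepsilon$, and $E:=\varepsilon r^{-2}\eta^{-n-2}$ is smaller than a suitable constant.
\end{itemize}
Then there is a real holomorphic map ${\cal F}=(\Phi(\theta,I;\omega),\omega):{\cal V}_{\sigma_+,(1-4\eta)r}\to{\cal V}_{\sigma,r}$, with $\Phi(\cdot\,;\omega)$ symplectic, such that $(N+P)\circ{\cal F}=N_++P_+$, where $N_+$ is a normal form and
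\[
|P_+|\le C\varepsilon\eta^{-n}\big(E+e^{-K(\sigma-\sigma_+-2\eta)}\big).
\]
Moreover $\sup|\partial_I^2Z_+|\le\sup|\partial_I^2Z|+CE$, $|\partial_I^2(Z_+-Z)(0,\omega)|\le CE$, and
\[
|\Delta({\cal F}-{\rm id})|+|\Delta(D{\cal F}-{\rm Id})\Delta^{-1}|\le CE,\qquad\Delta={\rm diag}(1,r^{-1},r^{-1}).
\]
\end{prop}
{\em Proof.} Let $\bar P$ be the mean of $P$ in $\theta$, let $P^\le$ be the sum of its harmonics with $|k|\le K$, and let $P^>=P-P^\le$. Put
\[
\chi=\sum_{0<|k|\le K}\frac{\hat P(k,I,\omega)}{i\la k,\partial_IN\ra}\,e^{i\la k,\theta\ra},
\]
so that $\{N,\chi\}=\bar P-P^\le$. We have $|\hat P(k)|\le\varepsilon e^{-\sigma|k|}$ and $\sum e^{-\eta|k|}\le C\eta^{-n}$. Hence $|P^\le|\le C\varepsilon\eta^{-n}$ and $|\chi|\le CE\eta^2r$ for $|\im\theta|<\sigma-\eta$, while
\[
|P^>|\le C\varepsilon\eta^{-n}e^{-K(\sigma-\sigma_+-2\eta)}\qquad\mbox{for }|\im\theta|<\sigma_++\eta .
\]
By Cauchy's estimates, $|\partial_I\chi|\le CE\eta$ and $|\partial_\theta\chi|\le CE\eta r$ for $|\im\theta|<\sigma-2\eta$, $|I|<(1-\eta)r$. So the flow $X^t$ of $\chi$ is defined for $0\le t\le1$, $|\im\theta|<\sigma-3\eta$, $|I|<(1-2\eta)r$, and
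\[
(N+P)\circ X^1=N+\bar P+P^>\circ X^1+\int_0^1\{tP^\le+(1-t)\bar P,\chi\}\circ X^t\,dt .
\]
The integral is bounded by $C\varepsilon\eta^{-n}E$.

To restore the frequency, let $\xi(\omega)=-\partial_I^2Z(0,\omega)^{-1}\partial_I\bar P(0,\omega)$. Then $|\xi|\le C\varepsilon/r\le CE\eta r$. We set $\Phi=X^1(\theta,I+\xi)$ and write
\[
(N+\bar P)(I+\xi)=e_++\la\omega,I\ra+Z_+(I)+\la y,I\ra,\qquad y=\partial_I(Z+\bar P)(\xi).
\]
The choice of $\xi$ and Cauchy's estimates give $|y|\le C(|\xi|^2/r+|\xi|\varepsilon/r^2)$. Thus $|\la y,I\ra|\le C\varepsilon E$, and we include this term in $P_+$. The bounds on $Z_+$ follow from $\partial_I^2Z_+(I)=\partial_I^2(Z+\bar P)(I+\xi)$. Finally $|\Delta({\cal F}-{\rm id})|\le CE\eta$ on ${\cal V}_{\sigma-3\eta,(1-3\eta)r}$, and Cauchy's estimate bounds $D{\cal F}$. \finishproof

\subsection{\it Setting the parameters}

Put $\delta=\gamma/4$, so that $(1+\delta)^3\le1+\gamma$. Given a large $K_0$, define $K_j$ by
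\[
A(K_j)=A_j:=(1+\delta)^jA(K_0),
\]
and set
\[
\sigma_j=(1+\delta){A^*}'(K_j),\quad h_j=c_0e^{-\psi(K_{j+1})},\quad r_j=\frac{(1+2^{-j})h_j}{2K_{j+1}},\quad\eta_j=\frac{2^{-j-4}}{K_{j+1}} .
\]
Here $c_0=\min(\delta/\Lambda,1/(2+R_1))$, and $R_1$ is fixed below, independently of $K_0$. Let ${\cal V}_j={\cal V}_{\sigma_j,r_j}$. By (\ref{tangent}),
\begin{equation}\label{gap}
K_{j+1}(\sigma_j-\sigma_{j+1})\ge(1+\delta)\delta A_j\ge1 .
\end{equation}
In particular $\sigma_{j+1}\le\sigma_j-4\eta_j$ and $r_j/h_j\le1/K_{j+1}\le\sigma_j$. Also $r_{j+1}\le(1-4\eta_j)r_j$.

The symbol $\pi_j$ stands for any quantity bounded by $C(2^jK_{j+2})^C$, with $C$ independent of $j$ and $K_0$. Since $\ln t=o(A(t))$ and $A_j$ grows geometrically,
\begin{equation}\label{pi}
\sum_j\pi_j\,e^{-\delta^2A_j}\to0\qquad\mbox{as }K_0\to\infty .
\end{equation}
For $0\le\lambda\le1$ put $\varepsilon_j=\lambda e^{-A_j}$ and $E_j=\varepsilon_jr_j^{-2}\eta_j^{-n-2}$. As $2\psi(K_{j+1})\le(1-4\delta)(1+\delta)A_j$, we get
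\begin{equation}\label{Ej}
E_j\le\lambda\pi_je^{2\psi(K_{j+1})-A_j}\le\lambda\pi_je^{-3\delta A_j}.
\end{equation}
For $K_j<m\le K_{j+1}$, (\ref{tangent}) gives $A^*(m)\ge A_j+m{A^*}'(K_{j+1})$. Hence
\begin{equation}\label{inject}
-W(m)+(1+\delta)^2m\,\sigma_{j+1}\le-(1+4\delta)A_j=-A_{j+1}-3\delta A_j .
\end{equation}

\subsection{\it Iteration and convergence}

Let $q^{(m)}=\la B^{(m)}I,I\ra$, where the blocks $B^{(m)}$ are taken independent of $\theta$, and let
\[
H_j=\la\omega,I\ra+\sum_{m\le K_j}\big(q^{(m)}+F^{(m)}\big).
\]
We construct maps ${\cal F}^j={\cal F}_0\circ\dots\circ{\cal F}_{j-1}=(U^j,V^j,\omega):{\cal V}_j\to{\cal V}_0$ such that
\begin{equation}\label{ind}
H_j\circ{\cal F}^j=N_j+P_j,\qquad|P_j|\le\varepsilon_j\ \mbox{ on }{\cal V}_j,
\end{equation}
where the normal form $N_j$ satisfies (a).

For $j=0$ take ${\cal F}^0={\rm id}$, $Z_0=\sum_{m\le K_0}q^{(m)}$ and $P_0=\sum_{m\le K_0}F^{(m)}$. Since $\Lambda K_0r_0\le1$, the derivatives of order at most two of $B^{(m)}$, $m\le K_0$, are bounded on ${\cal V}_0$ by $Cm^2e^{-W(m)}$. This is summable in $m$. Moreover, if $\omega_*\in\Omega_*$ and $|\omega-\omega_*|<r_0$, then $\partial_I^2Z_0(0,\omega)-2B(0,\omega_*)\to0$ uniformly as $K_0\to\infty$. We can therefore fix $R_1$ so that (a) holds with $R_1/2$ for all large $K_0$. Next, $|P_0|\le\varepsilon_0$ if we take $\lambda=C(K_0)\|F\|_W$ with a suitable $C(K_0)\ge1$. Once $K_0$ is fixed, the requirement $\lambda\le1$ determines $\epsilon$.

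Suppose that (\ref{ind}) holds up to $j$. For $0<|k|\le K_{j+1}$ we have on ${\cal V}_j$
\[
|\la k,\partial_IN_j\ra|\ge e^{-\psi(K_{j+1})}-(1+R_1)K_{j+1}r_j\ge h_j\ge r_j .
\]
Condition (c) follows from (\ref{pi}) and (\ref{Ej}). Proposition \ref{step} with $K=K_{j+1}$ and $\sigma_+=\sigma_{j+1}$ yields ${\cal F}_j$, $N_+$ and $P_+$. By (\ref{gap})--(\ref{Ej}),
\[
|P_+|\le\varepsilon_j\pi_j\big(e^{-3\delta A_j}+e^{-(1+\delta)\delta A_j}\big)\le\varepsilon_{j+1}/2 .
\]

Before adding new blocks we control the imaginary part of ${\cal F}^{j+1}$. Use the norms $|(\theta,z)|_i=\max(|\theta|,|z|/h_i)$, which increase with $i$. Since $h_i/r_i\le2K_{i+1}$, the operator norm of $D{\cal F}_i-{\rm Id}$ for $|\cdot|_i$ is at most $\pi_iE_i$. By the chain rule, (\ref{pi}) and (\ref{Ej}),
\begin{equation}\label{jac}
|D{\cal F}^{j+1}y|_0\le(1+\delta)|y|_{j+1}\qquad\mbox{for all vectors }y .
\end{equation}
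If $x\in{\cal V}_{j+1}$, then $|\im x|_{j+1}\le\sigma_{j+1}$, and the segment from ${\rm Re}\,x$ to $x$ lies in ${\cal V}_{j+1}$. As ${\cal F}^{j+1}$ is real, (\ref{jac}) gives $|\im{\cal F}^{j+1}(x)|_0\le(1+\delta)\sigma_{j+1}$. Since $\Lambda h_0\le\delta$,
\[
|\im U^{j+1}|+\Lambda|\im(V^{j+1},\omega)|\le(1+\delta)^2\sigma_{j+1}.
\]
Let $K_j<m\le K_{j+1}$. By (\ref{blocks}) and (\ref{inject}),
\[
|F^{(m)}\circ{\cal F}^{j+1}|\le C\lambda e^{-A_{j+1}-3\delta A_j}.
\]
In the same way, using Cauchy's estimates on polydiscs of radius $1/m$, the first and second derivatives of $q^{(m)}$ are bounded by $\pi_je^{-A_{j+1}-3\delta A_j}$ on the segment joining $(I,\omega)$ to $(V^{j+1},\omega)$. Also $|V^{j+1}-I|\le C\sum E_i\le C\lambda$. With sums over $K_j<m\le K_{j+1}$, define
\[
N_{j+1}=N_++\sum q^{(m)},\qquad P_{j+1}=P_++\sum\big((F^{(m)}+q^{(m)})\circ{\cal F}^{j+1}-q^{(m)}\big).
\]
The last sum is at most $\varepsilon_{j+1}\pi_je^{-3\delta A_j}\le\varepsilon_{j+1}/2$. In this step $\sup|\partial_I^2Z|$ increases, and $\partial_I^2Z(0,\omega)$ changes, by at most $\pi_je^{-3\delta A_j}$. By (\ref{pi}), condition (a) persists for all $j$ if $K_0$ is large. This completes the induction, and we now fix $K_0$.

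Put $t_j=K_{j+1}$, $\Phi^j(\theta,\omega)=(U^j,V^j)(\theta,0,\omega)$ and $S_j=\Phi^{j+1}-\Phi^j$. By Proposition \ref{step}, $S_j$ is defined for $|\im\theta|<\sigma_{j+1}$ and $\dist(\omega,\Omega_*)<3r_j/4$. By (\ref{jac}) it satisfies $|S_j|\le CE_j$ there. Now (\ref{Sj}) follows from (\ref{Ej}), because $A_j\ge(1-\delta)A(t_j)$ and $\pi_j\le e^{\delta A(t_j)}$. For real $\theta$, Cauchy's estimate gives $|\partial_\theta S_j|\le\pi_jE_j$. So $\Phi^j(\cdot,\omega)$ converges in $C^1$, for $\omega\in\Omega_*$, to a map $\Phi$ within $C\lambda$ of $(\theta,0)$. It is an embedding if $\epsilon$ is small, and it is Lagrangian because each $\Phi^j$ is.

Finally, the vector field of $N_j$ at $I=0$ is $(\omega,0)$, and that of $P_j$ at real points of $I=0$ has $|\cdot|_j$-norm at most $\pi_jE_j$. By (\ref{ind}) and (\ref{jac}), $X_{H_j}\circ\Phi^j-{\cal L}_\omega\Phi^j\to0$. Since $H_j\to H$ in $C^1$ on bounded real sets, $X_H\circ\Phi={\cal L}_\omega\Phi$. \finishproof

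\section{\it Persistence of the tori}

\subsection{\it Approximation lemma for Gevrey functions}

\begin{lemma}\label{approx}
Let $0<s_2<s$, $L\ge1$ and $W(t)\le s_2t^a+O(1)$. There are $\Lambda$ and $C$ such that any real function $F$ on $\T^n\times\R^{2n}$ with
\[
|\partial_z^\alpha\hat F(k,z)|\le\varepsilon e^{-s|k|^a}L^{|\alpha|}\alpha!^\rho\qquad\mbox{for all }k,\alpha,z
\]
satisfies $\|F\|_W\le C\varepsilon$.
\end{lemma}
{\em Proof.} Take an even $\varphi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. The Fourier multipliers $\varphi(D_i/N)$ in the variables $z_i$ are bounded on $L^\infty$, uniformly in $N$. Let $\Pi_N$ be their product. The operator $T_i$ with symbol $(1-\varphi(2\xi_i/N))/(\sqrt{-1}\,\xi_i)$ is convolution with a kernel of $L^1$ norm $C/N$, because $(1-\varphi(2\xi))/\xi\in H^1(\R)$. For every $q$,
\[
1-\varphi(D_i/N)=(1-\varphi(D_i/N))(T_i\partial_i)^q .
\]
Hence $|\partial^\alpha f|\le L^{|\alpha|}\alpha!^\rho$ implies $|f-\Pi_Nf|\le C(CL/N)^qq!^\rho$. Taking for $q$ the integer part of $(N/eCL)^a$, we get $|f-\Pi_Nf|\le Ce^{-c(N/L)^a}$.

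Put $G_0=0$ and $G_m=\sum_{|k|\le m}\Pi_{\Lambda_1m}\hat F(k,\cdot)\,e^{i\la k,\theta\ra}$ for $m\ge1$. If $\Lambda_1$ is large, then $|F-G_m|\le C\varepsilon e^{-s_2m^a}$. So $F^{(m)}=G_m-G_{m-1}$ is bounded by $C\varepsilon e^{-W(m)}$ on the real domain, and its spectrum lies in $\{|k|\le m,\ |\xi|\le2\Lambda_1m\}$. The Phragm\'en--Lindel\"of principle on the lines $\zeta\mapsto x+\zeta y$ gives (\ref{blocks}) with $\Lambda=4n\Lambda_1$. \finishproof

\subsection{\it Proof of Theorem \ref{main}}

We may assume $\Omega_\kappa\ne\emptyset$. If $\psi$ is not continuous, replace it by its linear interpolation at the integers. This leaves $\Omega_\kappa$ unchanged. It does not increase $b(\psi)$, since the new $\psi^*(t)$ is at most $(1+1/t)\psi^*(t+1)$.

Choose $\mu>\ell+2$ and $s_1>s'$ with $\mu b(\psi)+s_1<s$. Then choose $\gamma>0$ and $s_2$ so that
\[
(1-\gamma)\mu\ge\ell+2,\qquad(1-\gamma)s_1\ge s',\qquad(1+\gamma)(\mu b(\psi)+s_1)<s_2<s .
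\]
The gauge
\[
A(t)=\mu\psi(t)+(1-a)s_1t^a
\]
has $A^*=\mu\psi^*+s_1t^a$. It satisfies $2\psi\le(1-\gamma)A$ and $W(t)\le s_2t^a+O(1)$.

We use the following cut-off functions (cf.\ \cite[Sect.~1.3--1.4]{Ho}). Let $l_i>0$ with $\sum l_i<d/4$. Convolve the indicator function of the $d/4$-neighbourhood of a set with the normalized indicator functions of all the cubes $\{|x|\le l_i\}$. The result $\zeta$ equals $1$ near the set and vanishes outside its $d/2$-neighbourhood. Letting each derivative fall on a different factor, we get
\begin{equation}\label{cut}
|\partial^\alpha\zeta|\le(l_1\cdots l_{|\alpha|})^{-1}.
\end{equation}

{\em Reduction to (\ref{family}).} Let $\Omega_*=\kappa^{-1}\Omega_\kappa$. There is $c_1=c_1(n,\rho,R)>0$ such that $g(\kappa\omega)+\kappa I\in D$ whenever $\dist(\omega,\Omega_*)\le1/2$ and $|I|\le c_1$. Indeed, as long as the segment from $g(\kappa\omega)$ to this point stays in $D$, its image under $\nabla H^0$ stays in the closed ball of radius $\kappa/4$ about $\kappa\omega$, which is a compact subset of $\Omega$. On this domain
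\[
\kappa^{-2}\big(H(\theta,g(\kappa\omega)+\kappa I)-H^0(g(\kappa\omega))\big)
\]
has the form (\ref{family}), with
\[
B=\int_0^1(1-t)\nabla^2H^0(g(\kappa\omega)+t\kappa I)\,dt,\qquad F=\kappa^{-2}(H-H^0)(\theta,g(\kappa\omega)+\kappa I).
\]
Its KAM tori of frequency $\omega$ correspond to those of $H$ of frequency $\kappa\omega$. Also $B(0,\omega)^{-1}=2Dg(\kappa\omega)$.

The derivatives of order $|\alpha|\ge1$ of $(I,\omega)\mapsto g(\kappa\omega)+\kappa I$ are bounded by $\kappa C^{|\alpha|}\alpha!^\rho$. By Fa\`a di Bruno's formula (cf.\ \cite[Proposition A.3]{Pop}), $F$ and $B$ satisfy the bounds of Lemma \ref{approx} with $\varepsilon=C\epsilon_H$ and $\varepsilon=C$ respectively, where $L$ and $C$ depend only on $n,\rho,R$. We multiply them by a cut-off function with $l_i=c\,i^{-\rho}$ that equals $1$ near $\{|I|\le c_1/2\}\times\Omega_*$. This preserves the form of the bounds. So Theorem \ref{param} applies, with $\|F\|_W\le C\epsilon_H$. For small $\epsilon$ its tori lie where the cut-off equals $1$.

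{\em Regularity in the angles.} By (\ref{Sj}), the Fourier coefficients of $S_j$ are bounded by
\[
C\epsilon_H\exp\big(2\psi(t_j)-(1-\gamma/2)A(t_j)-{A^*}'(t_j)|k|\big).
\]
The graph of $s_1t^a$ lies below its tangents, so $A(t_j)+{A^*}'(t_j)|k|\ge\mu\psi(t_j)+s_1|k|^a$. Therefore
\begin{equation}\label{Sgev}
\|S_j(\cdot,\omega)\|_{s'}\le C\epsilon_H\,e^{-\ell\psi(t_j)-\gamma A(t_j)/2}\qquad\mbox{for complex }\omega,\ \dist(\omega,\Omega_*)<d_j .
\end{equation}

{\em Whitney extension.} The integers $N_j=\lceil A(t_j)\rceil$ are distinct. Let $\zeta_j$ be the cut-off function for $\Omega_*$ with $d=d_j$ and $l_i=\frac{d_j}8\min(1/N_j,N_j/i^2)$. Define
\[
(u,v)(\theta,\kappa\omega)=\sum_j\zeta_j(\omega)S_j(\theta,\omega).
\]
Then (i) holds. Let $q=|\alpha|$, and note that $q\le\max(N_j,q^2/N_j)$. By (\ref{cut}), (\ref{Sgev}), Cauchy's estimates and Leibniz' rule,
\[
\|\partial_\omega^\alpha(\zeta_jS_j)\|_{s'}\le C\epsilon_H\Big(Ct_je^{\psi(t_j)}\max(N_j,q^2/N_j)\Big)^qe^{-\ell\psi(t_j)-\gamma N_j/2}.
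\]
Since $\ln t_j=o(N_j)$, these bounds are summable for $q\le\ell$. If $\psi=o(t^a)$, then $\psi(t_j)=o(N_j)$ and they are summable for every $q$. This proves (ii) and the first part of (iii). For small $\epsilon$ we have $|v|\le c_1$, so $\Phi$ takes values in $\T^n\times D$.

If $\psi=\tau\ln t$, then $t_je^{\psi(t_j)}\le CN_j^{\rho'-1}$. Moreover $N^{\rho'-1}\max(N,q^2/N)\le\max(N,q)^{\rho'}$, because $\rho'\ge2$. The sum over $j$ is thus at most
\[
C^{q+1}\epsilon_H\sum_{N\ge1}\max(N,q)^{\rho'q}e^{-\gamma N/2}\le C_1^{q+1}q!^{\rho'}\epsilon_H ,
\]
and $q!\le n^q\alpha!$. \finishproof

\subsection{\it Upper bounds in Theorems \ref{crit} and \ref{ultra}}

If $s>2b(\psi_\omega)$, apply Theorem \ref{main} with $\psi=\psi_\omega$, $\ell=0$, a small $s'$, and $\kappa\le\min(1,1/L,\dist(\omega,\partial\Omega))$. It shows that $\omega$ is $s$-stable. We have already noted that $b(\psi_\omega)\le\frac\rho{\rho-1}\beta(\omega)$, and Lemma \ref{arith} with $w=t^a$ gives $b(\psi_\omega)\le(n-1)\beta(\omega)$.

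In Theorem \ref{ultra}, let $s>2(n-1)\beta_w(\omega)$ and let $\psi$ be the linear interpolation of $\psi_\omega$. By Lemma \ref{arith} we can choose $\mu>2$ and $s_1,\gamma>0$ so that $A=\mu\psi+s_1A_w$ satisfies $2\psi\le(1-\gamma)A$ and $W\le sw+O(1)$. Up to a constant, $H(\theta,I_0+I)$ has the form (\ref{family}), with
\[
B=\int_0^1(1-t)\nabla^2H^0(I_0+tI)\,dt,\qquad F=(H-H^0)(\theta,I_0+I).
\]
Both belong to ${\cal B}_s$. Restricting their Fourier integrals to $m-1\le|k|+|\xi|<m$ gives blocks satisfying (\ref{blocks}) with $\Lambda=n$. Theorem \ref{param} with $\Omega_*=\{\omega\}$ shows that $\omega$ is $s$-stable. \finishproof

\section{\it Optimality}

\subsection{\it One resonance: lower bounds in Theorems \ref{crit} and \ref{ultra}}

\begin{lemma}\label{sym}
Let $\Phi=(\theta+u,V)$ be a KAM torus of $H$ with non-resonant frequency $\omega$ and $|Du|\le1/2$. If $\xi\in\R^n$ and $\la\xi,\partial_\theta H\ra\equiv0$, then $Du\,\xi=0$.
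\end{lemma}
{\em Proof.} A continuous function on $\T^n$ that is invariant under the translations by $t\omega$ is constant. This applies to $\la\xi,V\ra$. It also applies to the pull-back of the symplectic form, $Y^TDV-DV^TY$, where $Y={\rm Id}+Du$. The latter has mean zero, so it vanishes (cf.\ \cite{He}). Put $y=Y^{-1}\xi$. Then $Y^TDVy=DV^T\xi=0$, so $D\Phi\,y=(\xi,0)$. The flow of $H$ preserves the vector field $(\xi,0)$, hence $y$ is invariant and therefore constant. Averaging $Yy=\xi$ gives $y=\xi$. \finishproof

Let $H=H^0+\varepsilon\cos\la k,\theta\ra$ with $\varepsilon>0$, where $\nu=\la k,\omega\ra$ is small. Suppose that $H$ has a KAM torus $(\theta+u,V)$ of frequency $\omega$, close in $C^1$ to the unperturbed torus $I=I_0$. By Lemma \ref{sym}, $Du$ vanishes on $k^\perp$, so $|{\cal L}_\omega u|\le|\nu|$. Since $\nabla H^0(V)=\omega+{\cal L}_\omega u$, we get $|V-I_0|\le C|\nu|$.

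Next, ${\cal L}_\omega V$ is parallel to $k$ and the orbits are dense. So any two values of $V$ differ by $xk$, with $|x|\le C|\nu|$. The corresponding values of $H^0$ differ by $x\nu+O(\nu^2)=O(\nu^2)$. But $H$ is constant on the torus, and the cosine takes the values $\pm1$ there. Hence $\varepsilon\le C\nu^2$, with $C$ independent of $k$.

Thus no such torus exists for $\varepsilon=2C\nu^2$. If $s<2\beta(\omega)$, the norm $C\nu^2e^{s|k|^a}$ of this perturbation tends to zero along a sequence of vectors $k$, so $\omega$ is not $s$-stable. The same argument applies with $w$ in place of $t^a$. This completes the proofs of Theorems \ref{crit} and \ref{ultra}, and Corollary \ref{iff} follows. \finishproof

\subsection{\it The Gevrey exponent in the frequencies}

\begin{prop}\label{index}
Let $\psi=\tau\ln t$ with $\tau>n-1$, $D=\{|I|<2\}$ and $H^0=\frac12\la I,I\ra$. Theorem \ref{main} becomes false if $\rho'$ is replaced by any $\rho''<\rho'$.
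\end{prop}
{\em Proof.} Fix a primitive $k\in\Z^n$. We claim that for small $\kappa$ the set
\[
E=\{\omega\in\Omega_\kappa:\ |\la k,\omega\ra|\le2\kappa|k|^{-\tau}\}
\]
has positive measure. Consider a section $\{|\omega|<1,\ \la k,\omega\ra=\nu\}$ with $1\le\nu|k|^\tau/\kappa\le2$. The Diophantine conditions for the multiples of $k$ hold on it. The condition for any other $l\in\Z^n$ removes a set of measure at most $C\kappa|l|^{-\tau}/\dist(l,\R k)$. The sum of $1/\dist(l,\R k)$ over such $l$ with $|l|\le N$ is $O(N^{n-1}\ln N)$. So the total measure removed is at most $C_k\kappa$, and the claim follows from Fubini's theorem.

Suppose the theorem holds with $\rho''$, and apply it to $H=H^0+\varepsilon\cos\la k,\theta\ra$. On $E$ we have ${\cal L}_\omega^2u=\varepsilon k\sin\la k,\theta+u\ra$. Hence
\[
\hat u(k,\omega)=\tfrac i2\,\varepsilon\la k,\omega\ra^{-2}\big(k+O(\varepsilon)\big),
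\]
where the remainder is smooth in $\omega$ and each of its derivatives is $O(\varepsilon)$. Smooth functions that agree on $E$ have the same derivatives almost everywhere on $E$. Differentiate $q$ times in a variable $\omega_j$ with $|k_j|\ge|k|/n$, use (iii), and let $\varepsilon\to0$. The powers of $\kappa$ cancel, and we obtain
\[
q!\,|k|^{(\tau+1)q}\le C^{q+1}q!^{\rho''}e^{s|k|^a},
\]
with $C$ independent of $k$ and $q$. Taking $q=\lceil|k|^a\rceil\to\infty$ gives $\rho''\ge\rho'$. \finishproof

\subsection{\it A cascade of resonances: proof of Theorem \ref{example}}

Fix an integer $m\ge1$. Put $M=m+1$, $r=n-1$, $d_0=1$, and $d_j=M^{(j-1)a}$ for $1\le j\le r$. Below, $Q$ tends to infinity along a sequence, $\varepsilon=e^{-Q^a}$, and all asymptotic notation refers to this limit.

\medskip\noindent
{\em 1. The frequency.} Start with a large $Q$, and let the successor of $Q$ be $\varepsilon^{-2d_r}$. To each $Q$ we attach a vector $\omega^Q$ with last coordinate $1$. Let $\omega^-$ be the previous one, equal to $(\frac12,\dots,\frac12,1)$ at the start. By the prime number theorem there are distinct primes $q_j\sim d_{j-1}^{\,\rho}Q/(1+\omega_j^-)$, $1\le j\le r$. With $e_j$ the standard basis vectors, put
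\[
q_j'=\lfloor q_j\omega^-_j\rfloor,\qquad k_j=q_je_j-q_j'e_n,\qquad l_1=k_1,\qquad l_j=ml_{j-1}+k_j .
\]
Then $|k_j|\sim d_{j-1}^{\,\rho}Q$ and $|l_j|\sim M^{j-1}Q$. Define $\omega^Q$ by $\la l_j,\omega^Q\ra=\varepsilon^{d_j}$ for $1\le j\le r$. It differs from $\omega^*=(q_1'/q_1,\dots,q_r'/q_r,1)$ by $O(\varepsilon)$, and from $\omega^-$ by $O(1/Q)$. So $\omega^Q$ converges to some $\omega$, with $\frac14<\omega_j<\frac34$ for $j\le r$, and $\omega-\omega^Q=O(\varepsilon^{2d_r})$. In particular
\[
\nu_j:=\la l_j,\omega\ra\sim\varepsilon^{d_j}.
\]

We check that $\beta(\omega)=1$. Let $Q_-$ precede $Q$, and let $Q_-^2<|k|\le Q^2$. As the $q_j$ are distinct primes, the integer vectors orthogonal to $\omega^*$ are exactly the integer combinations of the $k_j$. If $k$ is not one of them, then $|\la k,\omega^*\ra|\ge(q_1\cdots q_r)^{-1}$, so
\[
|\la k,\omega\ra|\ge cQ^{-r}\ge c\,e^{-C|k|^{a/2}}.
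\]
Otherwise $k=\sum_{i\ge j}x_il_i$ with $x_j\ne0$ and $x_i=O(Q)$, and then $|\la k,\omega\ra|\ge\nu_j/2$. In this case $k$ is an integer combination of $l_j,k_{j+1},\dots,k_r$. Each of these vectors has norm at least $(1-o(1))M^{j-1}Q$. At least half of that norm comes from the first $r$ coordinates, where their supports are disjoint. Whether one or several of them occur in $k$, we get $|k|\ge(1-o(1))M^{j-1}Q$. In all cases $\ln|\la k,\omega\ra|^{-1}\le(1+o(1))|k|^a$, with asymptotic equality for $k=l_j$. So $\omega$ is non-resonant and $\beta(\omega)=1$.

\medskip\noindent
{\em 2. The perturbation.} Define increasing affine functions of $s$ by
\[
\gamma_1=s-2,\qquad\gamma_j=m\gamma_{j-1}+sd_{j-1}-2d_j ,
\]
and let $s_j$ be the zero of $\gamma_j$. Put $\bar s=\max_{j\le r}s_j$. We shall prove that
\begin{equation}\label{claim}
s_c(\omega)\ge\bar s .
\end{equation}
This implies the theorem. Indeed $s_2=2+2(M^a-1)/M>2$. Moreover, for $a=1$ we have $M^{1-j}\gamma_j(s)\to s-2j$ as $M\to\infty$. So $s_r$ is arbitrarily close to $2(n-1)$ if $M$ is large and then $\rho$ is close to $1$. The opposite bound is in Theorem \ref{crit}.

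Let $p\ge2$ be the first index with $s_p=\bar s$. From now on $\gamma_j$ means $\gamma_j(\bar s)$, so $\gamma_j>0$ for $j<p$ and $\gamma_p=0$. Consider
\[
H=\tfrac12\la I,I\ra+Q^{-2}\sum_{j\le p}\varepsilon^{\bar sd_{j-1}}\cos\la k_j,\theta\ra .
\]
For $s<\bar s$ we have $\|H-H^0\|_{s,L}\to0$. Suppose, contrary to (\ref{claim}), that for a small fixed $\eta$ and all large $Q$ this Hamiltonian has a KAM torus of frequency $\omega$ with $|Du|\le\eta$.

The vectors $k_1,\dots,k_p$ span a primitive sublattice, so the subgroup of $\T^n$ which they annihilate is connected. By Lemma \ref{sym}, $u$ is constant on its cosets. Every point is within $C/Q$ of this subgroup, so the oscillation of $u$ is at most $C\eta/Q$. Hence the angles $\phi_j=\la l_j,\theta\ra$, $j\le p$, satisfy along a suitable orbit on the torus
\begin{equation}\label{drift}
|\phi(t)-\phi^0-t\nu|\le C\eta,\qquad\phi_p^0=\pi/2 .
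\end{equation}
We retain only the times $|t|\le1/\nu_p$.

Put $x_1=\phi_1$, $x_j=\phi_j-m\phi_{j-1}$, $G^Q_{ij}=\la l_i,l_j\ra/Q^2$, and define $J$ by $\dot\phi=\nu+G^QJ$. Then $(\phi,J)$ is an orbit of
\begin{equation}\label{red}
\la\nu,J\ra+\tfrac12\la G^QJ,J\ra+\sum_{j\le p}\varepsilon^{\bar sd_{j-1}}\cos x_j .
\end{equation}
The matrix $G^Q$ tends to a positive definite matrix $G$. Since $\la l_j,k_{j+1}\ra/Q^2$ has a positive limit, $G_{j,j+1}>mG_{jj}$.

\medskip\noindent
{\em 3. Elimination of the fast angles.} Call an error {\em negligible} if it is $O(\varepsilon^N)$ with $N$ large. Each of the $p-1$ reductions below lowers $N$ by a bounded amount, so it is enough to start with a sufficiently large fixed $N$. We show by induction on $j=1,\dots,p$ that, with time measured in units $1/\nu_j$, there is a curve $(\phi_j,\dots,\phi_p,J_j,\dots,J_p)$ with the following properties.
\begin{itemize}
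\item[(1)] Up to a negligible error, it solves Hamilton's equations for a real polynomial of fixed degree in the variables
\[
z_j=\lambda_je^{i\phi_j},\quad\lambda_j\sim\varepsilon^{\gamma_j};\qquad z_l=\varepsilon^{\bar sd_{l-1}}\nu_j^{-2}e^{ix_l},\quad j<l\le p,
\]
and their conjugates. The coefficients are holomorphic in $J$. They converge locally uniformly to those of
\begin{equation}\label{model}
J_j+\tfrac12\sum_{l,l'\ge j}G_{ll'}J_lJ_{l'}+c_j\,{\rm Re}\,z_j+\sum_{l>j}{\rm Re}\,z_l ,
\end{equation}
where the real number $c_j\ne0$ is independent of $\eta$ and $N$.
\item[(2)] The angles satisfy (\ref{drift}), in the new time, up to $o(1)$.
\item[(3)] $J\to0$ uniformly if $j<p$, and $J$ is bounded if $j=p$.
\end{itemize}

Suppose that these hold for some $j<p$. Since $\gamma_j>0$ and $\bar s>2$, all the $|z_l|$ are bounded by a positive power of $\varepsilon$. For $J$ in a small fixed ball, the divisors of the harmonics of bounded order that involve $\phi_j$ are at least $1/2$ in modulus. We remove these harmonics by Lie series, degree by degree in $(z,\bar z)$, until the remainder is negligible in $C^1$. The change of variables is $o(1)$-close to the identity in $C^1$. The coefficients of the resulting normal form depend continuously on the original ones.

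A monomial independent of $\phi_j$ is a product of the small constants $|z_j|^2$ and $|z_{j+1}|^2$, of $z_j^mz_{j+1}$ and the $z_l$ with $l>j+1$, and of their conjugates. Put $\nu'=\nu_{j+1}/\nu_j$ and
\[
\tilde z_{j+1}=z_j^mz_{j+1}/\nu'^2,\qquad\tilde z_l=z_l/\nu'^2\quad(l>j+1).
\]
These are the variables required in (1) for $j+1$. The action $J_j$ is now constant up to a negligible error, and we replace it by its initial value. What remains is a Hamiltonian $h(J)+\nu'^2{\cal P}(J,\tilde z,\bar{\tilde z})$ in the variables with indices greater than $j$. Here ${\cal P}$ has no constant term, and its coefficients of degree at least two tend to zero. The Hessian of $h$ is uniformly positive definite near $0$, so there is $J^*=o(1)$ with $\partial h(J^*)=(\nu_l/\nu_j)_{l>j}$.

Let $\lambda=\max|\tilde z_l|$. Along the curve, $\dot J=O(\nu'^2\lambda)$ and $\dot\phi=\partial h(J)+O(\nu'^2\lambda)$. On a time interval of length $T/\nu'$, $T\ge1$, the actions vary by $O(\nu'\lambda T)$. By (2), the mean of $\dot\phi$ on that interval is $\partial h(J^*)+O(\nu'/T)$. Therefore
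\begin{equation}\label{apriori}
|J-J^*|\le C\nu'(\lambda T+1/T).
\end{equation}
If $j+1<p$, then $\lambda\to0$, and we let $T\to\infty$ slowly. If $j+1=p$, then $\lambda\to1$, and we take $T=1$. Now use $(J-J^*)/\nu'$ as the new actions and rescale time, which divides the Hamiltonian by $\nu'^2$. We obtain (1)--(3) for $j+1$, except that we still have to prove $c_{j+1}\ne0$. Here $c_{j+1}/2$ is the coefficient of $z_j^mz_{j+1}$ at $J=0$ in the normal form of (\ref{model}).

The induction starts with the same rescaling of (\ref{red}), with $\nu'=\nu_1$, $J^*=0$ and $c_1=1$. Property (3) for $j=1$ follows as in (\ref{apriori}).

\medskip\noindent
{\em 4. The resonant coefficient.} Treat the $z_l$ and $\bar z_l$ as independent formal variables, and write $z=z_j$, $\zeta=z_{j+1}$. We work modulo the ideal generated by $\zeta^2$, by the $z_l$ with $l>j+1$, and by all the conjugates. This ideal is preserved by Poisson brackets. The normalizing map sends $\{J=0\}$ to an exact Lagrangian graph $J=-i\partial_\phi(T_0(z)+\zeta T_1(z))$, that is,
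\[
J_j=zT_0'+\zeta(zT_1'-mT_1),\qquad J_{j+1}=\zeta T_1 .
\]
On this graph (\ref{model}) equals $\frac12c_{j+1}z^m\zeta(1+O(z))$. The terms without $\zeta$ give
\[
y:=1+G_{jj}zT_0'=\sqrt{1-c_jG_{jj}z}.
\]
With $\varkappa=G_{j,j+1}/G_{jj}>m$, the terms linear in $\zeta$ give
\[
yzT_1'+\big(\varkappa(y-1)-my\big)T_1=\tfrac12(c_{j+1}z^m-1)+O(z^{m+1}).
\]
The function ${\cal E}=z^{-m}((1+y)/2)^{2\varkappa}$ is an integrating factor:
\[
z({\cal E}T_1)'={\cal E}\,(c_{j+1}z^m-1)/(2y)+O(z).
\]
The Laurent series on the left has no constant term. Substituting $y=1-2x$, that is $z=4x(1-x)/(c_jG_{jj})$, we find
\[
c_{j+1}={\rm Res}_{z=0}\,\frac{{\cal E}}{yz}=\Big(-\frac{c_jG_{jj}}4\Big)^m\binom{2\varkappa-m-1}{m}.
\]
This is non-zero because $\varkappa>m$. The induction is complete.

\medskip\noindent
{\em 5. Conclusion.} For $j=p$ we have $\lambda_p\to1$. Along a subsequence, the curves converge to a solution of $\ddot\phi=G_{pp}c_p\sin\phi$ with $|\phi(t)-t-\pi/2|\le C\eta$ for $|t|\le1$. If $\eta$ is small, then $\sin\phi\ge1/2$ on this interval, and so
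\[
\tfrac12G_{pp}|c_p|\le|\phi(1)+\phi(-1)-2\phi(0)|\le4C\eta .
\]
This is impossible for small $\eta$, and (\ref{claim}) follows. \finishproof

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{Theorem}{0}

The next lemma rests on the fact that, up to errors of order $\ln T$, the function $\psi_\omega$ has at most $n-1$ jumps on $[1,T]$.

\begin{lemma}\label{arith}
If $\omega$ is non-resonant and the weight $w$ satisfies {\rm(\ref{W})}, then
\[
\limsup_{t\to\infty}\psi_\omega^*(t)/w(t)\le(n-1)\beta_w(\omega).
\]
\end{lemma}
{\em Proof.} Write $\psi=\psi_\omega$. Let $T\ge1$ and $d=\ln(nT^n)$. Put $x_0=1$, and let $x_{i+1}$ be the least integer $x\le T$ with $\psi(x)>\psi(x_i)+d$, if there is one.

We claim that $x_n$ does not exist. Otherwise there are non-zero $k_0,\dots,k_n\in\Z^n$ with $|k_i|\le T$ and
\[
|\la k_{i+1},\omega\ra|<(nT^n)^{-1}|\la k_i,\omega\ra| ,\qquad0\le i<n.
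\]
Let $i$ be the largest index such that $k_i,\dots,k_n$ are linearly dependent. Then $k_i$ is a combination of the independent vectors $k_{i+1},\dots,k_n$. By Cramer's rule and Hadamard's inequality, its coefficients are at most $T^n$ in modulus. So $|\la k_i,\omega\ra|\le nT^n|\la k_{i+1},\omega\ra|$, a contradiction. Consequently, with at most $n-1$ terms in the sum,
\[
\psi(x)\le\psi(1)+d+\sum_{i\ge1}\psi(x_i)\,{\bf 1}_{x\ge x_i},\qquad1\le x\le T .
\]

We may assume $\beta_w(\omega)<\infty$. Take $\beta'>\beta_w(\omega)$, so that $\psi\le\beta'w+C$. Since $w$ increases and $w(x)/x$ decreases, $w(x_i)\min(1,t/x_i)\le w(t)$. Fix $0<\eta<1$ and take $T=T(t)=e^{\eta w(t)}$, which exceeds $t^2$ for large $t$. For such $t$,
\[
t\int_t^{T(t)}\frac{\psi(x)}{x^2}\,dx\le C+d+(n-1)\beta'w(t)\le\lambda w(t),\qquad\lambda=(n-1)\beta'+(n+1)\eta .
\]
Apply this at $t$, $T(t)$, $T(T(t))$, and so on. By (\ref{W}), the ratio $w(x)/x$ is multiplied by at most $\eta$ each time. Summing, we get $\psi^*(t)\le\lambda w(t)/(1-\eta)$ for large $t$. It remains to let $\eta\to0$ and $\beta'\to\beta_w(\omega)$. \finishproof

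\end{document}
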